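\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\PP}{\mathbf P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sm}{\mathrm{sm}}

\title{\bfseries Singular loci of self-dual\\ projective algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nondegenerate self-dual variety of dimension $n$ is a quadric, is a scroll, or has singular locus of dimension at least $n/2-6$. If its singularities are isolated, then it is smooth, a plane curve, or a surface in $\PP^3$. These facts are deduced from theorems on arbitrary dual pairs $X,\check X$ of nondegenerate varieties. The basic one is the sharp inequality
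$$\dim X+\dim\check X\leqslant N+1+\dim\Sing X+\dim\Sing\check X$$
for $X\subset\PP^N$, which holds unless both varieties are smooth.
\end{abstract}

\section*{1. Introduction}

It has been known since Pl\"ucker that projective duality converts tangency into singularity: the bitangents and flexes of a plane curve become the nodes and cusps of the dual curve. For this reason a projective variety $X$ and its dual $\check X$ are seldom smooth at the same time. The cases in which they are were found by Ein under a restriction on the codimension, which was recently removed by Fedorov.

\begin{theorem}[{\cite[Theorem 4.5]{E1}, \cite{F}}]\label{smooth}
Let $X\subsetneq\PP^N$ be a smooth complex $n$-dimensional variety not contained in a hyperplane. Then $\check X$ is smooth if and only if $X$ is one of the following:
\begin{itemize}
\item[\rm(i)] a quadric hypersurface,
\item[\rm(ii)] the Segre variety $\PP^1\times\PP^{n-1}\subset\PP^{2n-1}$,
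\item[\rm(iii)] the Grassmannian ${\rm Gr}(2,5)\subset\PP^9$,
\item[\rm(iv)] the spinor tenfold in $\PP^{15}$.
\end{itemize}
\end{theorem}

These varieties are {\it self-dual}, i.e., projectively equivalent to their duals, and so they are the only smooth self-dual varieties. Singular ones are plentiful. Popov \cite{P} and Popov and Tevelev \cite{PT} found large classes of them among the projectivized nilpotent orbit closures of Lie algebras and symmetric spaces. The Kummer and Coble quartics are examples of another kind.

It is natural to ask what lies between the short smooth list and these very singular examples. For hypersurfaces, Aluffi \cite[Proposition 3.9]{A} proved that a self-dual $n$-dimensional hypersurface of degree $\geqslant3$ has singular locus of dimension $\geqslant n/2-1$. In higher codimension we know of no earlier bound, nor of a result deciding whether isolated singularities can occur. Zak's inequality $\dim\check X\geqslant\dim X-\dim\Sing X-1$, \cite[Chapter I]{Z}, says nothing when $X$ is self-dual.

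In this paper we treat arbitrary codimension. We show that the quadrics and the scrolls, i.e., the varieties ruled by linear spaces of middle dimension, are the only self-dual varieties whose singular locus has dimension less than $n/2-6$. Neither the coefficient $1/2$ nor the constant $6$ can be improved, and the scrolls do occur. We also show that in dimension $\geqslant3$ the list of Theorem \ref{smooth} remains complete when isolated singularities are allowed. Normality is never assumed, and the theorems are proved for arbitrary dual pairs.

The main tool is a purity theorem for the conormal variety. Its proof adapts the topological argument for bundle maps of constant rank due to Lazarsfeld, Ilic and Landsberg, and Graham, see \cite{IL}, \cite{G}. We also use a Chern character computation made in \cite{F} for smooth pairs, and Ein's method \cite{E2} of deforming linear subspaces. In the last section we give examples and indicate what is left open.

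\section*{2. Main reductions}

The ground field is $\C$. Let $X\subsetneq\PP=\PP(V)$ be a closed irreducible subvariety, $N=\dim\PP$. {\it We always assume that neither $X$ nor $\check X$ lies in a hyperplane.} Equivalently, $X$ spans $\PP$ and is not a cone. With the convention $\dim\varnothing=-1$, put
$$n:=\dim X,\qquad c:=N-n,\qquad s:=\dim\Sing X,$$
and let $\check n,\check c,\check s$ be the same numbers for $\check X$. The {\it defects} of $X$ and $\check X$ are $k:=\check c-1$ and $\check k:=c-1$. We set
$$r:=n-k=\check n-\check k=n+\check n+1-N .$$
Since $X$ is not linear, $r\geqslant1$.

Let $W\subset X\times\check X$ be the conormal variety, i.e., the closure of the set of pairs $(x,H)$ such that the hyperplane $H$ is tangent to $X$ at the smooth point $x$. It is irreducible of dimension $N-1$. Let $p:W\to X$ and $q:W\to\check X$ be the projections, and put
\begin{gather*}
W_1:=p^{-1}(X_\sm),\qquad W_2:=q^{-1}(\check X_\sm),\qquad W^\circ:=W_1\cap W_2,\\
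D:=W_1\setminus W_2,\qquad \check D:=W_2\setminus W_1 .
\end{gather*}
Thus $D$ consists of the pairs $(x,H)$ with $x$ smooth on $X$ and $H$ singular on $\check X$.

\begin{theorem}\label{purity}
Every irreducible component of $D$ has codimension at most $\check c$ in $W$.
\end{theorem}

\begin{theorem}\label{ineq}
If at least one of $X$, $\check X$ is singular, then $r\leqslant s+\check s+2$, that is,
$$n+\check n\leqslant N+1+s+\check s .$$
\end{theorem}

Equality holds, for instance, for the Kummer quartic surface.

For a closed irreducible subvariety $B$ of a Grassmannian of linear subspaces of $\PP$, let $X_B$ be the union of the subspaces $\Lambda_b$, $b\in B$. Let $B^\perp$ be the family of their annihilators in $\check\PP$. We call $X$ a {\it scroll} if $r$ is even and $X=X_B$ with
$$\dim B=r/2,\qquad \dim\Lambda_b=n-r/2 .$$
In this case
\begin{equation}\label{perp}
\check X=X_{B^\perp}.
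\end{equation}
Indeed, a hyperplane tangent at a smooth point $x\in\Lambda_b$ contains $\Lambda_b$, so $\check X\subseteq X_{B^\perp}$. The latter variety is irreducible of dimension at most $r/2+N-1-(n-r/2)=\check n$. In particular, the dual of a scroll is a scroll. If $n=\check n$, then $\dim\Lambda_b=(N-1)/2$.

\begin{theorem}\label{smallcodim}
Assume that $n-c-s\geqslant7$, $\check n-\check c-\check s\geqslant7$ and $\min(n,\check n)\geqslant s+\check s+5$. Then $X$ is a quadric.
\end{theorem}

\begin{theorem}\label{half}
Assume that $\min(n,\check n)\geqslant s+\check s+13$ and that $X$ is not a quadric. Then $X$ is a scroll $X_B$ for a unique $B$. Moreover, $s\geqslant n-c-2$ and $\check s\geqslant\check n-\check c-2$.
\end{theorem}

\begin{theorem}\label{isolated}
Assume that $X$ and $\check X$ have at most isolated singularities. Then either both are smooth, or $X$ is a plane curve, or $X$ is a surface in $\PP^3$.
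\end{theorem}

For self-dual varieties these theorems give the following.

\begin{corollary}
Let $X$ be a self-dual variety not contained in a hyperplane and different from a quadric.
\begin{itemize}
\item[\rm(i)] If $s<n/2-6$, then $X$ is a scroll $X_B$, the family $B$ is projectively equivalent to $B^\perp$, and $s\geqslant n-c-2$.
\item[\rm(ii)] If $n\geqslant 2c+8$, then $s\geqslant n/2-2$.
\item[\rm(iii)] If $X$ is singular, then $s\geqslant(n-c-1)/2$.
\item[\rm(iv)] If $n\geqslant3$ and $s\leqslant0$, then $X$ is one of the varieties of Theorem {\rm\ref{smooth}}.
\end{itemize}
\end{corollary}

Here (i), (iii) and (iv) follow at once from Theorems \ref{half}, \ref{ineq} and \ref{isolated}. As to (ii), the inequalities $2s\leqslant n-5$ and $2c\leqslant n-8$ would give $n-c-s\geqslant7$, contrary to Theorem \ref{smallcodim}.

\medskip

We use the following known facts. Below, $X'$ denotes the section of $X$ by a general linear subspace $\PP'$ of codimension $s+1$. It is smooth of dimension $n':=n-s-1$ and of codimension $c$ in $\PP'$. If $n'\geqslant1$, it is irreducible and spans $\PP'$.

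\smallskip

(F1) By the Biduality Theorem, $W$ is also the conormal variety of $\check X$. So $W_1\to X_\sm$ is a $\PP^{\check k}$-bundle and $W_2\to\check X_\sm$ is a $\PP^k$-bundle. The fiber of the latter over $H$ is $L_H\times\{H\}$, where $L_H\subset X$ is a linear subspace. The Hessian at $x$ of the equation of $H$ restricted to $X$ defines a symmetric form $Q$ on the bundle $p^*T_X$ over $W_1$, with values in $\cO(1,1)$. At every point of $W_1$, $dp$ identifies $\ker dq$ with $\ker Q$. Hence the maximal rank of $Q$ is $r$, and $Q$ has rank $r$ everywhere on $W^\circ$. See \cite{E1}, \cite{T}.

\smallskip

(F2) A hyperplane is tangent to a smooth nondegenerate variety of codimension $c$ along a set of dimension at most $c-1$, \cite[Chapter I]{Z}.

\smallskip

(F3) The restriction $H^i(\PP,\Q)\to H^i(X_\sm,\Q)$ is bijective for $i\leqslant n-c-s-1$. Indeed, $H^i(\PP,\Q)\to H^i(X',\Q)$ is bijective for $i\leqslant n'-c$ by Barth's theorem \cite{B}. The map $H^i(X_\sm,\Q)\to H^i(X',\Q)$ is bijective for $i<n'$ by the Lefschetz theorem for smooth quasiprojective varieties, \cite[Part II]{GM}.

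\smallskip

(F4) A smooth nonlinear variety $Y$ of dimension $m$ and defect $l\geqslant5$ admits a morphism whose general fiber is a linear space of dimension $(m+l)/2$. Indeed, by \cite{BFS} there is a surjective morphism $Y\to S$ whose general fiber has Picard group $\mathbb Z$ and defect $l+\dim S$; here the defect of a linear space is its dimension. By \cite{F}, a smooth nonlinear variety of defect $\geqslant5$ is fibered in linear spaces, so its Picard group is not $\mathbb Z$. Hence the general fiber is linear, and $m-\dim S=l+\dim S$.

\smallskip

Let $E$ be the vector bundle of rank $r$ on $W^\circ$ with fiber $\widehat T_x/\widehat L_H$ at $(x,H)$. Here $\widehat T_x\subset V$ and $\widehat L_H\subset V$ are the cones over the embedded tangent space of $X$ at $x$ and over $L_H$. By (F1), $E(1,0)=p^*T_X/\ker Q$, so $Q$ gives a symmetric isomorphism
\begin{equation}\label{selfdual}
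E\simeq E^*(-1,1).
\end{equation}
Let $H\in\check X_\sm$ and let $\Pi\subseteq L_H\cap X_\sm$ be a linear subspace; we identify it with $\Pi\times\{H\}\subset W^\circ$. Then $E|_\Pi$ is a subbundle of the trivial bundle with fiber $V/\widehat L_H$, and there is an exact sequence
\begin{equation}\label{normal}
0\to\cO(1)^{k-\dim\Pi}\to N_{\Pi/X}\to E|_\Pi(1)\to0 .
\end{equation}
If $\Pi=\ell$ is a line, the summands of $E|_\ell$ have degrees $\leqslant0$. By \eqref{selfdual}, half of them have degree $0$ and half have degree $-1$. Thus, as in \cite{E1}, the existence of such a line implies that
\begin{equation}\label{line}
r=2\rho\ \text{ is even},\qquad N_{\ell/X}\simeq\cO(1)^{n-\rho-1}\oplus\cO^{\rho}.
\end{equation}

Theorems \ref{purity} and \ref{ineq} are proved in Section 3, Theorems \ref{smallcodim} and \ref{half} in Section 4, and Theorem \ref{isolated} in Section 5. The proofs of Theorems \ref{purity}, \ref{ineq} and \ref{isolated} do not use \cite{F}.

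\section*{3. Proofs of Theorems 2 and 3}

We start with a local counterpart of the results of \cite{IL}, \cite{G}. For corank one it is contained in \cite[Proposition 5.1]{EHU}.

\begin{lemma}\label{matrix}
Let $Q$ be a holomorphic symmetric $n\times n$ matrix of maximal rank $r\geqslant1$ on a connected complex manifold. Then every irreducible component of the set where ${\rm rk}\,Q<r$ has codimension at most $n-r+1$.
\end{lemma}

\begin{proof}
Let $d$ be the codimension of a component. Restrict $Q$ to a small ball $\Delta\subset\C^d$ transversal to this component at a general point. Then $Q_t$ has rank $r$ for $t\neq0$ and smaller rank for $t=0$. After shrinking $\Delta$ we can split off orthogonally a nondegenerate block of size ${\rm rk}\,Q_0$. This does not change $n-r$, so we may assume that $Q_0=0$. Consider
$$A:=\{(t,v)\in\Delta\times\C^n\mid Q_t(v,v)=1\}.$$
This is a Stein manifold of dimension $d+n-1$. Therefore $H_i(A,\mathbb Z/2)=0$ for $i>d+n-1$, \cite{AF}.

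On the other hand, $A$ lies over $\Delta\setminus\{0\}$, where $\C^n/\ker Q_t$ is an orthogonal bundle of rank $r$. The manifold $A$ is a bundle of affine spaces over the set of vectors of square $1$ in this orthogonal bundle. Reducing the structure group to the compact group ${\rm O}(r)$, we see that $A$ is homotopy equivalent to an $S^{r-1}$-bundle over $S^{2d-1}$. That is a closed manifold of dimension $2d+r-2$. Hence $2d+r-2\leqslant d+n-1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{purity}.} It suffices to show that $D$ has codimension at most $\check c$ at each of its points $w=(x,H)$.

If ${\rm rk}\,Q_w<r$, this follows from Lemma \ref{matrix}. Indeed, by (F1) the set where ${\rm rk}\,Q<r$ lies in $D$, and $n-r+1=\check c$.

If ${\rm rk}\,Q_w=r$, then $q$ has constant rank $\check n$ near $w$. So $q$ maps a neighborhood of $w$ submersively onto a smooth analytic branch $S$ of $\check X$ at $H$. Since $H$ is singular on $\check X$, there is a second branch $S'$ at $H$. The set $S\cap S'$ lies in $\Sing\check X$ and has codimension at most $\check c$ in $S$ at $H$. Its preimage in the neighborhood lies in $D$ and has the same codimension. \quad$\square$

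\begin{lemma}\label{codim}
If $D\neq\varnothing$, then $\codim_WD\geqslant n-1-s-\check s$. If $\check D\neq\varnothing$, then $\codim_W\check D\geqslant\check n-1-s-\check s$.
\end{lemma}

\begin{proof}
Suppose that a hyperplane $H$ is tangent to $X_\sm$ along a set of dimension $\geqslant c+s+1$. Then $H\cap\PP'$ is tangent to $X'$ along a set of dimension $\geqslant c$, contrary to (F2). So the fibers of $q:D\to\Sing\check X$ have dimension $\leqslant c+s$, and $\dim D\leqslant c+s+\check s$. As $\dim W=n+c-1$, this is the first claim. The second is symmetric.
\end{proof}

\begin{lemma}\label{meet}
If $n-c-s\geqslant3$, then every prime divisor of $X_\sm$ meets every complete curve lying in $X_\sm$.
\end{lemma}

\begin{proof}
By (F3), the class of the divisor is a rational multiple of the hyperplane class. The multiple is positive, because a general one-dimensional linear section of $X$ lies in $X_\sm$ and meets the divisor in a nonempty finite set.
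\end{proof}

\noindent{\it Proof of Theorem \ref{ineq}.} Assume that $r\geqslant s+\check s+3$. Then $n-1-s-\check s\geqslant k+2>\check c$. By Theorem \ref{purity} and Lemma \ref{codim}, $D=\varnothing$. Likewise $\check D=\varnothing$, so
\begin{equation}\label{equal}
W_1=W_2=W^\circ .
\end{equation}
If one of $X,\check X$ is smooth, then by \eqref{equal} so is the other. It remains to get a contradiction when $s,\check s\geqslant0$. We may assume that $k\geqslant\check k$, and that $s\leqslant\check s$ if $k=\check k$.

Let $k=0$. Then $X$ is a hypersurface of some degree $d$, and $W^\circ=X_\sm$ with $\cO(0,1)=\cO_X(d-1)$. So $Q$ is a nondegenerate form on $T_{X_\sm}$ with values in $\cO_X(d)$. Since $s\leqslant n-3$, there is a complete curve in $X_\sm$. Comparing degrees on it, we get $2(n+2-d)=nd$, i.e., $d=2$. But a singular quadric is a cone.

Let $k\geqslant1$. By \eqref{equal}, $L_H\subset X_\sm$ for all $H\in\check X_\sm$. By \eqref{line}, $r$ is even, so $r\geqslant4$. We claim that
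\begin{equation}\label{three}
n-c-s=(r-s-1)+(k-\check k)\geqslant3 .
\end{equation}
As $r-s-1\geqslant\check s+2$, this is clear if $k>\check k$ or $\check s\geqslant1$. In the remaining case $s=\check s=0$, and it follows from $r\geqslant4$.

Call two points of $X_\sm$ {\it linked} if they lie in the same $L_H$ with $H\in\check X_\sm$. Let $F_i(x)$ be the set of points joined to $x\in X_\sm$ by a chain of $i$ links. By \eqref{equal}, the chains of length $i$, with their hyperplanes, form a tower of projective bundles over $X_\sm$. Hence $F_0(x)\subseteq F_1(x)\subseteq\dots$ are complete irreducible subvarieties of $X_\sm$. The sequence is constant as soon as two successive terms coincide. So the sets $F(x):=F_n(x)$ are the classes of an equivalence relation. Its graph $R\subset X_\sm\times X_\sm$ is closed and irreducible, and both projections of $R$ are proper.

Let $f$ be the dimension of a general class, so that $\dim R=n+f$. We have $f<n$, because the classes are complete and $X_\sm$ is not. Take general points $x$ and $z\notin F(x)$. A general linear subspace of codimension $f+1$ through $z$ misses $F(x)$ and meets $F(z)$ only at $z$. Let $Z$ be its intersection with $X_\sm$. The set $R\cap(Z\times X_\sm)$ has dimension $\geqslant n-1$ at $(z,z)$, and its fiber over $z$ under the second projection is the single point $(z,z)$. So its image, the union of the classes $F(y)$ for $y\in Z$, is a closed subset of $X_\sm$ of dimension $\geqslant n-1$. This subset is disjoint from $F(x)$, which contains a line. This contradicts \eqref{three} and Lemma \ref{meet}. \quad$\square$

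\section*{4. Classification for small singular loci}

We need two lemmas which recognize scrolls. The first is a version, for singular $X$, of an argument of Ein \cite{E2}.

\begin{lemma}\label{planes}
Assume that $X_\sm$ contains a plane with normal bundle $\cO(1)^a\oplus\cO^b$. Then through a general point of $X$ there passes a linear space of dimension $a+2$ contained in $X$.
\end{lemma}

\begin{proof}
The bundle $\mathcal N=\cO(1)^a\oplus\cO^b$ on $\PP^2$ is rigid. So the planes in $X_\sm$ with this normal bundle form an open subset $G$ of the Hilbert scheme of $X$. They cover a dense subset of $X$, since $\mathcal N$ is globally generated and $H^1(\mathcal N)=0$.

Let $x$ be a point of one of these planes. Since $H^1(\mathcal N\otimes I_x)=0$, the planes of $G$ through $x$ form a smooth variety of dimension $h^0(\mathcal N\otimes I_x)=2a$. Take one of its components and regard the members as lines in $\PP(T_xX)$. Let $Y$ be the closure of their union; it is irreducible. The points of $Y$ represent lines of $X$ through $x$, and a general one has normal bundle $\cO(1)^{a+1}\oplus\cO^b$. Hence $\dim Y\leqslant a+1$.

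Through a general point of $Y$ there passes a family of lines of $Y$ of dimension $2a+1-\dim Y\geqslant a$. These lines sweep out a variety of dimension $\geqslant a+1$, which must be $Y$. So $Y$ has dimension $a+1$ and is a cone with vertex at each of its general points. Therefore $Y$ is linear, and the lines through $x$ that it represents fill a linear space of dimension $a+2$.
\end{proof}

\begin{lemma}\label{scroll}
Assume that $k\geqslant1$ and $\dim(L_H\cap\Sing X)\leqslant k-2$ for general $H$, so that $r=2\rho$ by \eqref{line}. Assume also that through a general point of $X$ there passes a linear space of dimension $n-\rho$ contained in $X$. Then this space is unique, $X$ is a scroll $X_B$ for a unique $B$, and $s\geqslant n-c-2$.
\end{lemma}

\begin{proof}
Let $(x,H)\in W^\circ$ be general and let $\ell\subseteq L_H$ be a general line through $x$. Then $\ell\subset X_\sm$. Let $\Lambda\subset X$ be any linear space of dimension $n-\rho=k+\rho$ through $x$. As $\Lambda\subset H$, the space $T_x\Lambda$ is isotropic for the form $Q_{(x,H)}$ of rank $2\rho$. It has the largest dimension possible for an isotropic subspace, so it contains the kernel $T_xL_H$. Thus $\ell\subset\Lambda$. By \eqref{line}, $N_{\ell/\Lambda}$ is the only subbundle of $N_{\ell/X}$ isomorphic to $\cO(1)^{n-\rho-1}$. This determines $\Lambda$.

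Let $B$ be the irreducible component of the variety of such spaces that covers $X$, and let $\mathcal U\to B$ be the universal family. By what we have proved, the evaluation map $e:\mathcal U\to X$ is birational. So $\dim B=\rho$, $X$ is the scroll $X_B$, and $B$ is unique.

Let $\Lambda=\Lambda_b$. Since $x$ is general, $b$ is a smooth point of $B$ and $e$ is \'etale at $(b,x)$. On $\{b\}\times\ell$, both $T_{\mathcal U}$ and $e^*T_X$ have degree $n-\rho+1$. Hence $e$ is \'etale along the whole of this line. By Zariski's Main Theorem the fibers of $e$ over $X_\sm$ are connected, so $e^{-1}(\ell)=\{b\}\times\ell$. Therefore the spaces parametrized by a general hyperplane section of $B$ sweep out a divisor of $X_\sm$ disjoint from $\ell$. By Lemma \ref{meet}, $n-c-s\leqslant2$.
\end{proof}

\noindent{\it Proof of Theorem \ref{smallcodim}.} If $X$ and $\check X$ are smooth, then $n-c\geqslant6$, and $X$ is a quadric by Theorem \ref{smooth}. Assume that one of them is singular. By Theorem \ref{ineq}, $k=n-r\geqslant3$ and $\check k=\check n-r\geqslant3$. By Lemma \ref{codim}, $D$ and $\check D$ are empty or have codimension $\geqslant4$.

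Let $h,\xi\in H^2(W^\circ,\Q)$ be the classes of $\cO(1,0)$ and $\cO(0,1)$. Since $W_1$ is smooth and $\codim D\geqslant4$, the map $H^6(W_1,\Q)\to H^6(W^\circ,\Q)$ is injective. By (F3) and the projective bundle formula for $W_1\to X_\sm$, it follows that
\begin{equation}\label{indep}
h^3,\ h^2\xi,\ h\xi^2,\ \xi^3\ \text{ are linearly independent in }H^6(W^\circ,\Q).
\end{equation}

We now compute with Chern characters, as is done in \cite{F} in the smooth case. The bundle $E$ is the quotient of a bundle pulled back from $X_\sm$ by a bundle pulled back from $\check X_\sm$. Applying (F3) to $X$ and to $\check X$, we get
$$g_i:=i!\,\ch_i(E)=a_ih^i-b_i\xi^i,\qquad a_i,b_i\in\Q,\quad i=1,2,3 .$$
Put $t:=(h-\xi)/2$. By \eqref{selfdual}, the components of $\ch(E)e^t$ in $H^2$ and $H^6$ vanish:
$$g_1+rt=0,\qquad g_3+3g_2t+3g_1t^2+rt^3=0 .$$
Hence $g_3+3g_2t=2rt^3$. By \eqref{indep} we may compare the coefficients of $h^2\xi$. This gives $-\frac32a_2=-\frac34r$, i.e., $a_2=r/2$.

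Let $H\in\check X$ be general. Since $k\geqslant3$ and $\codim\check D\geqslant4$, a general plane $\Pi\subset L_H$ lies in $X_\sm$. In particular $r=2\rho$. As $\xi|_\Pi=0$, we have
$$\ch(E|_\Pi)=2\rho-\rho h+\rho h^2/2=\ch(\cO^\rho\oplus\cO(-1)^\rho),$$
so $\chi(E|_\Pi)=\rho$. By Serre duality and \eqref{selfdual}, $H^2(E|_\Pi)$ is dual to $H^0(E|_\Pi(-2))$. The latter space is zero, because $E|_\Pi$ is a subbundle of a trivial bundle. Thus $h^0(E|_\Pi)\geqslant\rho$.

The sections of $E|_\Pi$ are constant vectors, so they give a subbundle $\cO^\rho\subset E|_\Pi$. It is isotropic for the nondegenerate form \eqref{selfdual}, whose values lie in $\cO(-1)$. Hence the quotient is $\cO(-1)^\rho$. Every extension of sums of line bundles on $\PP^2$ splits, so \eqref{normal} gives
$$N_{\Pi/X}\simeq\cO(1)^{n-\rho-2}\oplus\cO^\rho .$$
By Lemmas \ref{planes} and \ref{scroll}, $n-c-s\leqslant2$. This contradicts the hypothesis. \quad$\square$

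\bigskip

\noindent{\it Proof of Theorem \ref{half}.} By Theorem \ref{smallcodim}, one of the numbers $n-c-s$ and $\check n-\check c-\check s$ is at most $6$. In view of \eqref{perp}, the assertion is symmetric in $X$ and $\check X$. So we may assume that $\check n-\check c-\check s\leqslant6$. Then
$$k=\check c-1\geqslant\check n-\check s-7\geqslant s+6 ,$$
and hence $n'=r+k-s-1\geqslant r+5$.

The Hessians of the tangent hyperplanes of $X'$ are the restrictions of those of $X$ to the tangent spaces of $X'$. Their rank is at most $r$. It equals $r$ at a general point, since $\PP'$ is general and $n'\geqslant r$. So the smooth variety $X'$ has defect $n'-r\geqslant5$. By (F4), $r=2\rho$ is even and $X'$ has a morphism whose general fiber $\Lambda'$ is a linear space of dimension $n'-\rho$.

Let $\Pi\subset\Lambda'$ be a plane. The chain $\Pi\subset\Lambda'\subset X'\subset X_\sm$ filters $N_{\Pi/X}$ with quotients $\cO(1)^{n'-\rho-2}$, $\cO^\rho$ and $\cO(1)^{s+1}$. Hence
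$$N_{\Pi/X}\simeq\cO(1)^{n-\rho-2}\oplus\cO^\rho.$$
By Lemma \ref{planes}, $X$ is covered by linear spaces of dimension $n-\rho$. By Lemma \ref{codim}, $D$ and $\check D$ are empty or have codimension $\geqslant12$. So Lemma \ref{scroll} applies to $X$: it is a scroll $X_B$ for a unique $B$, and $s\geqslant n-c-2$.

By \eqref{perp}, $\check X$ is covered by linear spaces of dimension $\check n-\rho$. We also have $\check k\geqslant1$: if both varieties are smooth then $\check k=k$ by Theorem \ref{smooth}, and otherwise $\check k=\check n-r\geqslant11$ by Theorem \ref{ineq}. So Lemma \ref{scroll} applies to $\check X$ as well and gives $\check s\geqslant\check n-\check c-2$. \quad$\square$

\section*{5. Classification for isolated singularities}

{\it Proof of Theorem \ref{isolated}.} Assume that one of $X,\check X$ is singular. By Theorem \ref{ineq},
$$r\leqslant s+\check s+2\leqslant2 .$$
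We may assume that $k\geqslant\check k$. If $k=0$, then $X$ and $\check X$ are hypersurfaces of dimension $r\leqslant2$, as required. We show that the case $k\geqslant1$ is impossible.

Since $\check X$ lies in no hyperplane, a general $H\in\check X$ contains none of the finitely many singular points of $X$. So $L_H\subset X_\sm$. By \eqref{line}, $r=2$, and therefore $s=\check s=0$.

Let $(x,H)\in W^\circ$ be general and let $\ell\subseteq L_H$ be a line through $x$. By \eqref{line}, $N_{\ell/X}\simeq\cO(1)^{n-2}\oplus\cO$. So the directions of the deformations of $\ell$ through $x$ are dense in a hypersurface of $\PP(T_xX)$. These directions are isotropic for the form $Q_{(x,H)}$, which has rank $2$. Hence the hypersurface is a hyperplane, and $X$ contains a linear space of dimension $n-1$ through $x$.

By Lemma \ref{scroll}, there are a $\PP^{n-1}$-bundle $\mathcal U$ over a smooth complete curve (the normalization of $B$) and a birational morphism $e:\mathcal U\to X$ which embeds the fibers linearly. The morphism $e$ is finite, since a contracted curve would meet all the fibers and $X$ would be a cone. Hence $e$ is an isomorphism over $X_\sm$.

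Consider the double point scheme of $e:\mathcal U\to\PP$, \cite[Section 9.3]{Fu}. It lies in the blow-up of $\mathcal U\times\mathcal U$ along the diagonal. Its points are the pairs of distinct points with the same image and the tangent directions killed by $de$. It is finite, because $e^{-1}(\Sing X)$ is finite and $\dim\ker de\leqslant1$ everywhere. But it is locally defined by $N$ equations, so each of its components has dimension at least
$$2n-N=n-c=1+k-\check k\geqslant1 .$$
Therefore it is empty. So $e$ is an embedding and $X$ is smooth, contrary to $s=0$. \quad$\square$

\section*{6. Examples}

{\it Varieties associated with symmetric spaces}

\smallskip

Let $\varphi$ be a nondegenerate quadratic form on $\C^{a+2}$, $a\geqslant1$, and put
$$X:=\{(u:v)\in\PP(\C^{a+2}\oplus\C^{a+2})\mid\varphi(u)=\varphi(v)=0\}.$$
This is the projectivized null-cone of the isotropy module of a product of two complex spheres. It is self-dual, \cite[Theorem 6]{PT}, and it is singular exactly where $u=0$ or $v=0$. So $n=2a+1$, $r=2a$ and $s=a=(n-1)/2$. For odd $a$ the linear subspaces of $X$ have dimension at most $a$, so $X$ is not a scroll.

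Thus the coefficient $1/2$ in parts (i)--(iii) of the Corollary is optimal. So is the constant $6$ in part (i), since the spinor tenfold is not a scroll and has $s=-1=n/2-6$.

\medskip

{\it Self-dual scrolls with small singular locus}

\smallskip

The next theorem shows that scrolls cannot be omitted from Theorem \ref{half}, and that the bound $s\geqslant n-c-2$ for them is within $2$ of the truth.

\begin{theorem}\label{exist}
Let $\rho\geqslant1$ and $m\geqslant3\rho+1$. Let $(V,\omega)$ be a symplectic space of dimension $2m$, and let $B$ be a general $\rho$-dimensional linear section of its Lagrangian Grassmannian ${\rm LG}$ in the Pl\"ucker embedding. Then $X_B$ is self-dual and spans $\PP(V)$. It has $n=m+\rho-1$, $c=m-\rho$ and $s\leqslant n-c=2\rho-1$.
\end{theorem}

\begin{proof}
By Bertini's theorem, $B$ is smooth and irreducible. Write $U_b\subset V$ for the Lagrangian subspace corresponding to $b$, and let $e:\mathcal U\to\PP(V)$ be the evaluation map of the universal family over $B$. The scheme-theoretic fiber of $e$ over $v$ is $B\cap\Omega_v$. Here $\Omega_v\subset{\rm LG}$ is the smooth subvariety of codimension $m$ formed by the Lagrangians containing $v$.

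The pairs $(Z,v)$, where $Z\subset\Omega_v$ is a subscheme of length $2$, form a variety of dimension
$$2(\dim{\rm LG}-m)+2m-1=2\dim{\rm LG}-1.$$
Each $Z$ imposes two conditions on each of the $\dim{\rm LG}-\rho$ hyperplanes defining $B$. So the closed set $\Sigma$ of those $v$ for which $B\cap\Omega_v$ has length $\geqslant2$ has dimension at most $2\rho-1$. Over the complement of $\Sigma$ the map $e$ is a closed embedding. This gives the values of $n$ and $c$ and the bound for $s$.

The same count shows that two general members of $B$ are transversal. Hence $X_B$ spans $\PP(V)$.

Identify $V$ with $V^*$ by means of $\omega$. Then $B^\perp=B$, so the dual of $X_B$ is contained in $X_B$. Conversely, let $v\in\PP(U_b)$. The hyperplane $v^\perp$ contains the image of $de$ at $(b,x)$ if and only if $\omega(v,\tau(x))=0$ for all $\tau\in T_bB\subset{\rm Hom}(U_b,V/U_b)$. These $\rho$ linear conditions define in $\PP(U_b)$ a subspace of dimension at least $m-1-\rho>2\rho-1$. It contains a point outside $\Sigma$, and $v^\perp$ is tangent to $X_B$ at this smooth point. So $X_B$ is contained in its dual.
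\end{proof}

For $\rho=1$ the curve $B$ has positive genus by adjunction, so $X_B$ is not among the rational varieties of Theorem \ref{smooth}. By Theorem \ref{isolated}, $s=1$. Hence in every dimension $n\geqslant4$ there are self-dual varieties whose singular locus is a curve, although there are none whose singular locus is finite and nonempty.

\medskip

{\it Open cases}

\smallskip

Two questions are not settled here. We do not know whether Aluffi's bound $s\geqslant n/2-1$ holds for every singular self-dual variety that is not a scroll; the Corollary gives it up to an additive constant. We also do not know whether a singular scroll as in part (i) of the Corollary can be normal.

\end{document}
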